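# On the global regularity of hydroelastic waves with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buffoni and Burton showed that certain water waves with vorticity, beneath a surface that resists bending, are stable for as long as the flow remains regular. They asked whether it remains regular for all time. We answer the corresponding question for localized disturbances of an infinite channel. A smooth two-dimensional flow with compactly supported vorticity, beneath a massless elastic sheet under tension, can break down only if the sheet approaches itself or the bottom. The bending law is fully nonlinear, the data may be large, the surface may overhang and the vorticity may reach the surface. Below an explicit energy threshold all solutions are global. We also obtain stability for all time of hydroelastic solitary waves under rotational perturbations. The periodic case remains open.

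## 1 Introduction

For a fixed depth $Q>0$, we consider curves $\mathcal S$ with an arclength parametrisation $z=x+iy$, $z_s=e^{i\theta}$, such that

- $y$ and $\theta$ belong to $H^\infty(\mathbb R)=\bigcap_rH^r(\mathbb R)$,
- $y>-Q$ and $z$ is injective.

The fluid occupies the region $\Omega$ between $\mathcal S$ and the line $y=-Q$. The curve need not be a graph. We write $\kappa=\theta_s$ for its curvature, and define its clearance and excess length by
$$d=\min\Big\{\inf(y+Q),\ \inf_{s\ne s'}\frac{|z(s)-z(s')|}{|s-s'|}\Big\},\qquad \ell=\int(1-\cos\theta)\,ds .$$
A *state* is such a curve together with a divergence-free field $u\in H^\infty(\Omega)$, tangent to the bottom, whose vorticity $\zeta=\partial_xu_2-\partial_yu_1$ has bounded support. The support may meet $\mathcal S$.

Given gravity $g>0$ and tension $T\ge0$, the evolutionary problem is
$$\begin{aligned}&u_t+u\cdot\nabla u=-\nabla(\mathrm{Pr}+gy)&&\text{in }\Omega,\\&\mathcal S\text{ moves with the fluid},\\&\mathrm{Pr}=\Pi:=\kappa_{ss}+\tfrac12\kappa^3-T\kappa&&\text{on }\mathcal S.\end{aligned}\tag{1.1}$$
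This is the problem of [BB, Section 5], with $E=1/2$, $\beta=1$ and decay in place of periodicity. The bending law is that of Toland [To]. A *smooth solution* is a family of states satisfying (1.1) for which all space and time derivatives of $y,\theta,u$ are bounded in $L^2$, locally in time. It conserves the distribution function of $\zeta$ and the energy
$$\mathcal L=\frac12\int_\Omega|u|^2+\frac g2\int_{\mathcal S}y^2dx+T\ell+\frac12\int\kappa^2ds,$$
each term of which is non-negative.

We prove that a smooth solution can be continued as long as $d$ stays away from zero and $\ell$ stays bounded (Theorem 5.1). The second condition is automatic when $T>0$. In particular the solution is global, whatever the sup norm and derivatives of its vorticity, if
$$\mathcal L<\min\big\{8(2-\sqrt2)\sqrt T,\ TQ,\ Q^2\sqrt{gT/2}\big\}.\tag{1.2}$$

**Earlier work.** In a fixed planar domain global regularity goes back to Wolibner and Yudovich [Yu]. For the nonlinear bending law, local well-posedness is proved in [AS] and, at low regularity, by Wan and Yang [WY], who also survey the local theory with vorticity. For an irrotational fluid under a *linear* plate with inertia, global weak solutions are constructed in [AKT], and global well-posedness is proved by Alazard, Shao and Yang [ASY]. A global result for gravity waves with two point vortices is given in [SSW]. We know of no earlier global regularity theorem for a free-boundary Euler equation with general vorticity reaching the surface.

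Several ideas below are borrowed. Arclength variables are used for this problem in [AS], and cubic corrections of the energy in [HIT, WY]. The combination of corrected density–flux identities with an interaction Morawetz functional is due to Ifrim and Tataru [IT1, IT2], building on [PV]. We also use Kato's local smoothing argument [Ka] and the logarithmic inequalities of [BKM, BW].

**Overview of the paper.** Section 2 writes the problem as a dispersive system of order $5/2$ on $\mathcal S$, forced by the vorticity. Section 3 bounds its nonlinear terms by a quantity that measures how far the surface is locally from a monochromatic wave. Section 4 controls this quantity, and gains $3/4$ of a derivative locally. Section 5 shows that, for bounded vorticity, this gain is just enough to bound $\nabla u$ up to one logarithm. Section 6 treats stability, and the Appendix local existence.

**Some open questions.**

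– Does the theorem hold for periodic waves, as asked in [BB]? Our proof uses the fact that short waves leave every bounded region.

– Can the support of the vorticity be unbounded?

## 2 The equations on the free surface

In Sections 2–4 we fix a smooth solution on a bounded interval $[0,t^*)$ along which
$$d\ge d_0>0,\qquad \ell\le\ell_0 .\tag{2.1}$$
Constants written $C$, or implied by $\lesssim$, depend only on the Sobolev exponents in use. Constants written $C_*$, or implied by $\lesssim_*$, may also depend on the parameters, the initial state, $t^*$, $d_0$ and $\ell_0$. We write $\|\cdot\|_r$ for the norm of $H^r(\mathbb R)$, and $\|q\|_{r,s}=\|\langle\cdot-s\rangle^{-2}q\|_r$. Fix a real even $P\in C_c^\infty(-\frac12,\frac12)$ with $\int P^2=1$, and put $\widehat\Phi=P*P$ and $\tilde q=\Phi*q$.

For $T'>0$ let $c(y)=\min\{gy^2/2,T'\}$. By Green's formula $\int c(y)dx\le\frac g2\int y^2dx$. Since $T'-(T'-c)\cos\theta\ge\sqrt{T'c}\,|y_s|$,
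$$\frac g2\int y^2dx+T'\ell\ \ge\ 2\int_0^{\max|y|}\min\{r\sqrt{gT'/2},\,T'\}\,dr .\tag{2.2}$$
Hence $|y|\lesssim_*1$.

Write $u=\nabla\varphi+v$, where $v=(\Psi_y,-\Psi_x)$, $-\Delta\Psi=\zeta$ and $\Psi\in H^1_0(\Omega)$. The two parts are orthogonal in $L^2$. On $\mathcal S$, let $U$ and $V$ be the tangential and outward normal components of $\nabla\varphi$, let $Z=U-iV$, and let $\tau$ be the tangential component of $v$. The curve moves by $z_t=(W+iV)e^{i\theta}$, where $W_s=\kappa V$. We choose the origin of $s$ by $\int\chi_2(s)(x-s)ds=0$, where $\chi_2\ge0$ is a fixed bump of mass one with $\ell_0\chi_2\le\frac12$. Then $|x-s|\le\ell_0$.

Kinematics and Kelvin's theorem for $U+\tau$ give
$$\kappa_t=(W\kappa)_s+V_{ss},\qquad U_t=(WU)_s+\big(\tfrac12V^2-\tfrac12U^2-\Pi-gy\big)_s+R,\tag{2.3}$$
$$R=-\tau_t+(W\tau)_s-\big(\tau U+\tfrac12\tau^2\big)_s .$$
Let $\Lambda$ be smooth, even and positive, and $\omega$ smooth and odd, with
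$$\Lambda=\big(|\xi|/(\xi^2+T)\big)^{1/2},\qquad\omega=\xi\big(|\xi|(\xi^2+T)\big)^{1/2}\qquad(|\xi|\ge1).$$
Our unknown is $w=(w^+,w^-)$, where $w^\pm=\kappa\mp\Lambda(D)U$.

The scaling $(z,t)\mapsto(\lambda z,\lambda^{5/2}t)$ divides $\mathcal L,T,g$ by $\lambda,\lambda^2,\lambda^4$. Taking $\lambda$ large and using the trace theorem on nearly flat unit arcs, we may assume that
$$T\le1,\quad y+Q\ge10,\quad|z(s)-z(s')|\ge\tfrac12\min\{|s-s'|,20\},\quad\|w\|_0\le\varepsilon .\tag{2.4}$$
Here $\varepsilon$ is as small as we wish, depending on the finitely many exponents in use.

Let $\mathbf z(\alpha+i\beta)$ map $\Sigma=\mathbb R\times(-1,0)$ conformally onto $\Omega$, preserving the ends, with $\mathbf z(0)=z(0)$. Then
$$Vs_\alpha=-i\tanh(D_\alpha)(Us_\alpha),$$
and we write $V=\mathcal VU$.

**Lemma 2.1.** *We have $|\mathbf z'|\approx_*1$. On bounded intervals $\log\alpha_s$ has the Sobolev regularity of $\theta$, with tame bounds. The operator $\mathcal V$ is bounded for $\|\cdot\|_{r,s}$, $-2\le r\le1$, with norm $\lesssim_*1$.*

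*Proof.* The domains are uniformly $C^{3/2}$, so Schauder estimates bound the harmonic function $\beta$ in $C^{3/2}$. Suppose that $|\nabla\beta|$ were not bounded below. Translating and passing to a limit would give a $C^{3/2}$ domain whose conformal map degenerates, contrary to Kellogg's theorem.

The imaginary part of $\log\mathbf z'$ is $\theta$ on the top and $0$ on the bottom, so the second claim is the local regularity of conjugate functions. In particular $\alpha_s$ is bounded in $H^1$ on unit intervals. The change of variable therefore preserves $H^r$ for $0\le r\le2$, and the last claim follows by duality. ∎

For $\sigma\ge0$ put $\varpi=\langle s\rangle^{-5/4}$ and
$$\mathbf S_\sigma=\int\varpi\|w\|^2_{\sigma+\frac34,s}ds,\quad\mathbf T_\sigma^2=\int\langle s\rangle^{-3/4}\|w\|^2_{\sigma+\frac14,s}ds,\quad\mathbf R_\sigma=\|\varpi^{-1/2}R\|_{\sigma-\frac54}.$$
Hölder's inequality gives
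$$\mathbf T_\sigma\lesssim\mathbf S_\sigma^{1/6}\|w\|_\sigma^{2/3}.\tag{2.5}$$

**Lemma 2.2.** *Let $\mathcal P_\beta=\sinh((1+\beta)D)/\sinh D$, let $\mathcal B$ be the transpose of $\psi\mapsto\nabla\mathcal P_\beta\psi$, and let $\mathbf u=\overline{\mathbf z'}\,u\circ\mathbf z$. Then, with $\zeta$ pulled back to $\Sigma$,*
$$\tau s_\alpha=-\int_{-1}^0\mathcal P_\beta(\zeta|\mathbf z'|^2)d\beta,\qquad Rs_\alpha=\mathcal B(\zeta\mathbf u)+D\coth D\,(\tau V)-\partial_\alpha\big(\tau U+\tfrac12\tau^2\big).\tag{2.6}$$
*Moreover $\|R\|_{-5/4,s}\lesssim_*1+\|w\|_{1/4,s}$, and $\mathbf R_\sigma\lesssim_*1+\mathbf T_\sigma$ for $\sigma\in\{0,\frac12\}$.*

*Proof.* Let $\psi^\natural$ be the harmonic extension of a test function $\psi$ that vanishes on the bottom. Green's formula gives $\int\tau\psi\,ds=-\int_\Omega\zeta\psi^\natural$. If $\psi_t=W\psi_s$, then $\partial_t\psi^\natural=-V\partial_n\psi^\natural$ on $\mathcal S$. Since $\zeta$ is transported,
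$$\int(\tau_t-(W\tau)_s)\psi\,ds=-\int_\Omega\zeta u\cdot\nabla\psi^\natural-\int\tau V\partial_n\psi^\natural ds .$$
This proves (2.6).

Next,
$$\frac d{dt}\int x^2|\zeta|\le2\|u\|_{L^2}\|\zeta\|_{L^\infty}^{1/2}\Big(\int x^2|\zeta|\Big)^{1/2},$$
so $\int x^2|\zeta|\lesssim_*1$. Hence, within unit distance of $z(s)$, the $L^1$ norm of $\zeta$ is $\lesssim_*\langle s\rangle^{-2}$ and its $L^2$ norm is $\lesssim_*\langle s\rangle^{-1}$.

The kernels in (2.6) decay exponentially, and the Poisson kernel is bounded by the inverse distance. So the norm of $\tau$ in $L^\infty\cap H^{1/2}(s-1,s+1)$ is $\lesssim_*\langle s\rangle^{-1}$. Such functions are multipliers of $H^{\sigma-1/4}$.

For the term $\mathcal B(\zeta\mathbf u)$, note that $\psi\in H^{5/4-\sigma}$ gives $\nabla\mathcal P_\beta\psi\in H^{3/4-\sigma}(\Sigma)$, and that $H^{\sigma+1/4}\cdot H^{3/4-\sigma}\subset L^2$ in two dimensions. The local $H^{\sigma+1/4}$ norm of $\mathbf u$ is $\lesssim_*e(s)+\|w\|_{\sigma+1/4,s}$, where $e$ is the contribution of $v$ and is bounded in $L^2\cap L^\infty$. Therefore, after enlarging $e$,
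$$\|R\|_{H^{\sigma-5/4}(s-1,s+1)}\lesssim_*\langle s\rangle^{-1}\big(e(s)+\|w\|_{\sigma+1/4,s}\big).$$
Both estimates follow by summation. ∎

We now separate the local part of $\mathcal V$ from the far field. Let $\chi\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. Let $\mathcal T$ be convolution with p.v. $\chi(h)/\pi h$. Its symbol is $-i\gamma(\xi)$, where $\gamma$ is odd, $\gamma'$ is a Schwartz function and $\gamma(\pm\infty)=\pm1$.

The function $\varphi_x-i\varphi_y$ is holomorphic and extends by the reflection $z^*=\bar z-2iQ$. Cauchy's formula with kernel $e^{-z^2}/\pi z$ gives
$$V=\mathcal TU+\operatorname{Re}\mathcal KZ+\operatorname{Re}\big(e^{i\theta}\mathfrak h(s,z(s))\big),\tag{2.7}$$
where
$$\mathcal KZ=-\int\frac{\chi(h)}{\pi h}\frac{\delta}{1+\delta}Z(s-h)dh,\qquad\delta=\int_0^1\big(e^{i(\theta(s-\lambda h)-\theta(s))}-1\big)d\lambda,$$
$$\mathfrak h(s,z)=\int\frac{e^{-(z-z(s'))^2}-\chi(s-s')}{\pi(z-z(s'))}Z(s')ds'-\int\frac{e^{-(z-z(s')^*)^2}}{\pi(z-z(s')^*)}\bar Z(s')ds' .$$
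By (2.4), $\mathfrak h(s,\cdot)$ is holomorphic for $|z-z(s)|<\frac14$. Let $\theta_\flat,z_\flat$ be the convolutions of $\theta,z$ with a fixed even bump of mass one, and define the *far coefficients*
$$\mathfrak h_j(s)=e^{i(j+1)\theta_\flat}\,\partial_z^j\mathfrak h(s,z_\flat)/j! .$$

**Lemma 2.3.** *With $D_t=\partial_t-\widetilde W\partial_s$, for each $l\ge0$,*
$$|\partial_s^l\mathfrak h_j|\lesssim_*10^j\|w\|_{-1,s},\qquad|\partial_s^lD_t\mathfrak h_0|\lesssim_*1+\|w\|^2_{1/2,s}.$$

*Proof.* The kernels in $\mathfrak h$ are smooth functions of $s'$ and $z(s')$ with Gaussian decay. As functions of $s'$ they are thus bounded in $H^2$ with any polynomial weight. The first estimate follows from Lemma 2.1 and Cauchy's inequalities.

In $D_t\mathfrak h_0$, the terms where the derivative falls on the kernel contain $V$ or a difference $W(s')-\widetilde W(s)$. They satisfy the stated bound because $W_s=\kappa V$. The other terms are integrals of such a kernel $\psi$ against
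$$Z_t-(WZ)_s=(1-i\mathcal V)\Big(R-\big(\tfrac12|Z|^2+\Pi+gy\big)_s\Big)+i(VZ)_s .$$
This identity holds because the time derivative of the complex potential is holomorphic and real on the bottom.

Move $\mathcal V$ onto $\psi$. By Lemma 2.1, the weighted $H^{5/2}$ norms of $\psi$ and of its image are $\lesssim_*1+\|\kappa\|_{1/2,s}$. This handles $\kappa_{sss}$. For the rest use $\|Z\|_{0,s}\lesssim_*\|w\|_{1/2,s}$, $H^{1/2}\subset L^4$ and Lemma 2.2. ∎

For an $n$-linear Fourier multiplier acting on components of $w$, let $\bar\xi=\sum\xi_j$ and let $N_1\ge\dots\ge N_n$ be the numbers $\langle\xi_j\rangle$ in decreasing order. We say that the operator is $O(M)$ if its symbol and the derivatives of order at most $30$ are bounded by $C^nM$. We say that it is $O_*(M)$ if it has in addition one or two arguments $\mathfrak h_j$, $j\le n$, and the bound may contain $C_*$ and powers of their frequencies. We repeatedly use the fact that $\prod\langle\xi_j\rangle^{-e_j}$ is largest when the smallest exponents are given to the largest frequencies.

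**Lemma 2.4.** *There are expansions $V=\sum_{n\ge1}V_n+\sum_{n\ge0}V_n^*$ and*
$$w^\pm_t\pm i\omega(D)w^\pm=(W\kappa)_s\mp\Lambda(WU)_s+\sum_{n\ge2}\mathcal N^\pm_n+\sum_{n\ge1}\mathcal N_n^{*\pm}\mp\Lambda R+\mathfrak r^\pm,$$
*in which the index $n$ is the degree in $w$, with the following properties.*

1. *$V_n=O(N_1^{1/2}\prod_{j\ge2}N_j^{-1})$ and $V_n^*=O_*(\prod N_j^{-1})$. For $n\ge2$, also $V_n=O((N_1N_2)^{-1/4}\prod_{j\ge3}N_j^{-1})$.*
2. *$\mathcal N_n=O(N_1(N_2N_3)^{-1/4}\prod_{j\ge4}N_j^{-1})$ for $n\ge3$, and $\mathcal N^*_n=O_*(N_1\prod_{j\ge2}N_j^{-1})$.*
3. *$\mathcal N_2=O(\langle\bar\xi\rangle N^{1/2})$, where $N$ is the least of $N_2$ and $\langle\bar\xi\rangle$. If the smallest of the three frequencies and one other are taken as variables, derivatives in them gain $N^{-1}$ and $N_1^{-1}$ respectively. The part that maps a high frequency of $w^\pm$ to the same component is $c\,\partial_sw^\pm+O(N^{3/2})$, where $c$ is a multiplier of order $\frac12$ applied to the low frequency.*
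4. *$\mathcal N_1^{*\pm}=c_1\partial_sw^\pm+(c_1\partial_s+c_2\mathcal T\partial_s)w^\mp$, where $c_1,c_2$ are real and are obtained from $\operatorname{Re}\mathfrak h_0,\operatorname{Im}\mathfrak h_0$ by smooth multipliers.*
5. *$\|\mathfrak r\|_r\lesssim_*1+\|w\|_r$ for $r\ge0$. The symmetrized symbols of $V_n$ and $\mathcal N_n$ are odd.*

*Proof.* Expand $\mathcal K=\sum\mathcal K_n$ in powers of $\kappa$. If $\eta$ is the frequency of $Z$, the symbol of $\mathcal K_n$ is a combination, with coefficients of total size $C^n$, of integrals
$$\iint\frac{\chi(h)}{\pi h}e^{-i\eta h}\prod_{j=1}^n\frac{e^{-i\lambda_j\xi_jh}-1}{i\xi_j}\,dh\,d\lambda,$$
in which each $\lambda_j$ is uniformly distributed on $[0,1]$ (some may coincide). Factors with $|\xi_j|\le1$ are smooth amplitudes, and the others produce finite differences of $\gamma$. Let $X_1\ge X_2$ be the two largest $\langle\xi_j\rangle$. Then
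$$\mathcal K_n=O\Big(\prod\langle\xi_j\rangle^{-1}\min\{1,X_1/\langle\eta\rangle\}^8\Big),\qquad\mathcal K_n=O\Big(\prod\langle\xi_j\rangle^{-1}X_2/\langle\eta\rangle\Big)\ \ (n\ge2).\tag{2.8}$$
The first bound holds because differences of $\gamma$ decay rapidly beyond the sum of the increments. Any exponent could replace $8$. For the second, apply the first to all factors but the largest, $\xi_1$, and use
$$\int_0^1(1+|\eta+\lambda\xi_1|/X_2)^{-2}d\lambda\lesssim X_2/\langle\eta\rangle .$$

Taylor's formula gives
$$e^{i\theta}\mathfrak h=\sum_j\mathfrak h_j\,e^{i(\theta-\theta_\flat)}\big[e^{-i\theta_\flat}(z-z_\flat)\big]^j .$$
This involves only differences of nearby values of $\theta$, so its part of degree $n$ is $O_*(\prod N_j^{-1})$. We solve (2.7) by a Neumann series, which converges by (2.4). Then $V_1=\mathcal TU$, and $V_n$ is a sum of chains of operators $\mathcal K_l$ applied to $U$.

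The first operator of a chain gives a factor $(X/\langle\eta\rangle)^{3/4}$, with $X$ one of its curvature frequencies. This proves (1). The last operator absorbs $\langle\bar\xi\rangle^2$ at the cost of $X'^2$, with $X'$ one of its own curvature frequencies. If $n\ge3$, then $X$ and $X'$ can be taken from different arguments; for a chain of length one, use the geometric mean of the two bounds in (2.8). This gives (2) for $\partial_s^2V_n$. For $\Lambda\partial_s(V^2-\kappa^3)$ and for the starred terms, (2) follows directly from (1).

If $\Gamma'=\gamma$, the symbol of $V_2$, acting on $\hat\kappa(\xi)\hat U(\eta)$, is
$$\gamma(\eta)\,\frac{\Gamma(\xi+\eta)-\Gamma(\eta)-\xi\gamma(\eta)}{i\xi^2}=O\big(\langle\bar\xi\rangle N_1^{-2}\big).\tag{2.9}$$
That of $\frac12(V_1^2-U^2)_s$ is $-\frac i2\bar\xi(1+\gamma(\eta)\gamma(\eta'))$. The bounds in (3) follow. When one argument has low frequency, the terms of first order in the other are
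$$-V_1\mathcal T\kappa_s+(\mathcal T^2U)\kappa_s\ \text{ in }\kappa_t,\qquad V_1\mathcal TU_s-UU_s\ \text{ in }U_t .$$
The terms containing $V_1$ have opposite signs, so they exchange $w^+$ and $w^-$. This proves the rest of (3).

Similarly, with $\mathfrak h_0=h'+ih''$, the first-order terms linear in $\mathfrak h_0$ are $-h'\mathcal T\kappa_s+(\mathcal Th'-h'')\kappa_s$ and $h'\mathcal TU_s$. This gives (4).

We put in $\mathfrak r$ the gravity term, the terms of degree $0$, and the linear terms of order at most $0$. Finally, without the far field, (2.7) is preserved by $(\kappa,U,V)(s)\mapsto(\kappa,U,-V)(-s)$, which gives the oddness. ∎

## 3 Multilinear estimates

Put $\pi_0=\langle s\rangle^{-4}$, $q_\xi=P(D-\xi)q$ and
$$q^\sharp(s,\xi)=\big(\pi_0*|q_\xi|^2\big)^{1/2}(s).$$
Then $\|\langle\xi\rangle^rq^\sharp(s,\cdot)\|_{L^2}\approx\|q\|_{r,s}$. Since $\pi_0*\pi_0\approx\pi_0$, averaging $(q^\sharp)^2$ against $\pi_0$ changes it only by a bounded factor.

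**Lemma 3.1.** *Let $\rho$ be an $n$-linear expression in $q_1,\dots,q_n$ that is $O(M)$ where $|\bar\xi|\le3$, with $M$ varying by at most $C^n$ on unit cubes. Then*
$$|\tilde\rho(s)|\le C^n\int_{|\bar\xi|\le n+3}M\prod_j\|q_{j,\xi_j}\|_{L^2}\,d\xi .$$
*For each $\xi$, any seven of the factors may be replaced by $q_j^\sharp(s,\xi_j)$. The same holds for any other smoothing kernel with spectrum in $[-2,2]$.*

*Proof.* Write $q_j=\int P(D-\xi_j)q_{j,\xi_j}d\xi_j$. Expand the factors that are not selected as Fourier integrals, and use $\|\widehat{q_\xi}\|_{L^1}\lesssim\|q_\xi\|_{L^2}$. In the selected variables the symbol is supported in a unit cube, so its kernel is bounded by $C^nM\prod\langle s_j-s\rangle^{-3}$. Now apply the Cauchy–Schwarz inequality. ∎

We label the frequency $\xi$ of $w^\pm$ by $k=\pm\langle\xi\rangle$. Integrals in $\xi$ include the sum over both signs. With $f=w^\sharp(s,\cdot)$, define
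$$\Delta_\sigma(k,k')=(|k|+|k'|)^{2\sigma}+(|k|+|k'|)^{2\sigma-\frac12}(k-k')^2,$$
$$Y_\sigma(s)=\iint\Delta_\sigma f(\xi)^2f(\xi')^2d\xi\,d\xi',\qquad\mathbf Y_\sigma=\int Y_\sigma\,ds .$$
Let
$$M_n=N_1^{2\sigma+1}(N_3N_4)^{-1/4}\prod_{j\ge5}N_j^{-1},\qquad M_n'=N_1^{2\sigma+1}\prod_{j\ge3}N_j^{-1}.$$
We call a quartic expression *degenerate* if, for all large $K$, its symmetrized symbol is
$$O\Big(K^{2\sigma-\frac12}\big(1+\sum\big||\xi_j|-K\big|\big)\Big)$$
whenever its four arguments are the same component of $w$, $|\bar\xi|\le3$, and all $|\xi_j|$ are within $K/8$ of $K$.

**Lemma 3.2.** *Let $\rho$ have degree $n$ in $w$, and write $Y=Y_\sigma(s)$.*

1. *If $\rho=O(M_n)$, and either $n\ge5$ or $n=4$ and $\rho$ is degenerate, then $|\tilde\rho(s)|\lesssim(C\varepsilon)^{n-4}Y$.*
2. *If $\rho=O_*(M_n)$ and $n\ge4$, then $|\tilde\rho(s)|\lesssim_*(C\varepsilon)^{n-4}Y$.*
3. *If $\rho=O_*(M'_n)$ and $n\ge3$, then $|\tilde\rho(s)|\le(C\varepsilon)^{n-3}(Y+C_*\|w\|^2_{\sigma,s})$.*
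4. *Let $n=3$ and $\{\sigma_1,\sigma_2\}=\{\sigma,0\}$. If $\rho=O(N_1^{2\sigma_1+1/2})$, then $|\tilde\rho(s)|\,\|w\|^2_{\sigma_2,s}\lesssim\varepsilon Y$. If $\rho=O(N_1^{2\sigma_2-1})$, then $|\tilde\rho(s)|\,\|w\|^2_{\sigma_1+3/4,s}\lesssim\varepsilon Y$.*

*Proof.* Let $a=\|f\|_{L^2}\lesssim\varepsilon$. Choose $k_0$ such that $\int\Delta_\sigma(k,k_0)f^2\le Y/a^2$.

If $|k_0|$ is below a large fixed constant, or if $Y\ge a^4|k_0|^{2\sigma+3/2}$, put $\varrho=1$ and $f_c=0$, and define $K\gtrsim|k_0|$ by $Y=a^4K^{2\sigma+3/2}$. Otherwise put $K=|k_0|$, let $f_c$ be the restriction of $f$ to the *core* $|k-k_0|\le K/10$, and define $\varrho$ by the first relation below. In both cases, with $f_r=f-f_c$,
$$Y=a^4K^{2\sigma+3/2}\varrho^2,\qquad K^{-3/4}\lesssim\varrho\le1,$$
$$\|(K+|k|)^{\sigma+3/4}f_r\|_{L^2}\lesssim a\varrho K^{\sigma+3/4},\qquad\|(1+|k-k_0|)f_c\|_{L^2}\lesssim aK\varrho .$$
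In particular $\|f_c\|_{L^1}\lesssim a(K\varrho)^{1/2}$ and $\|f_r\|_{L^1}\lesssim a\varrho K^{1/2}$. For the norms
$$H=\||k|^{\sigma+1/2}\cdot\|_{L^2},\qquad A=\||k|^{-1/4}\cdot\|_{L^1},\qquad A'=\||k|^{-1}\cdot\|_{L^1},$$
we obtain
$$\begin{gathered}H(f_c)\lesssim aK^{\sigma+\frac12},\quad H(f_r)\lesssim a\varrho K^{\sigma+\frac12},\quad A(f_c)\lesssim a\varrho^{\frac12}K^{\frac14},\quad A(f_r)\lesssim a\varrho K^{\frac14},\\ A'(f)+\|w\|_{-1,s}\lesssim a\varrho .\end{gathered}\tag{3.1}$$

On the domain of integration in Lemma 3.1, $N_1\lesssim nN_2$. By Young's inequality, the weight $M_n$ gives $H^2A^2A'(C\varepsilon)^{n-5}$ when $n\ge5$. Here the five largest frequencies are measured locally and the others globally. By (3.1) this proves (1) for $n\ge5$.

For $n=4$, the bound $H^2A^2\lesssim Y/\varrho$ must be improved by a factor $\varrho$. There are three cases.

- If at least two factors are $f_r$, this follows from (3.1).
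- If exactly one is, its frequency is comparable to $K$, since three core frequencies cannot nearly cancel. The bound is then $K^{2\sigma+1/2}\|f_r\|_{L^2}\|f_c\|_{L^2}\|f_c\|_{L^1}^2\lesssim Y$.
- If none is, degeneracy gives $K^{2\sigma-1/2}\cdot aK\varrho\cdot a\cdot a^2K\varrho=Y$.

By Lemma 2.3 and (3.1), a far coefficient contributes a factor $C_*a\varrho$, with rapid decay in its frequency. This proves (2). In (3) it gives $C_*a\varrho\,H^2A'\lesssim_*K^{-1/2}Y$. This is at most $Y$ if $K$ is large, and $\lesssim_*a^4$ otherwise.

For (4), we claim that a cubic expression $O(N_1^r)$ is bounded by $a^3K^{r+1}\varrho^2$ for $-1\le r\le2\sigma+\frac12$. Let $r\ge0$. Three core factors cannot occur. Two core factors give $a^3K^{r+1/2}\varrho^{3/2}$, which suffices as $K\varrho\gtrsim1$. Two or three factors $f_r$ give $a^3K^{r+1/2}\varrho^2$. For $r<0$, a core factor forces $N_1\gtrsim K$, and we use the case $r=0$. Three factors $f_r$ give $a^3\varrho^3K^{r+1}$. The claim implies (4), because $\|w\|_{r,s}\lesssim aK^r$ for $0\le r\le\sigma+\frac34$. ∎

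**Lemma 3.3.** *$\|\widetilde W_s\|_{L^\infty}\lesssim_*1+\mathbf Y_0^{1/2}$ and $|\widetilde W(0)|\lesssim_*1+\mathbf S_0^{1/2}$.*

*Proof.* We have $\widetilde W_s=\Phi*(\kappa V)$. The symbol of $\kappa V_1$ is odd and of order $\frac12$. So, on two copies of the same component of $w$, it symmetrizes to
$$O\big(N_1^{-1/2}\langle\bar\xi\rangle\big).\tag{3.2}$$
On different components it contributes $\int\langle\xi\rangle^{1/2}f^+f^-\lesssim Y_0^{1/2}$, as $\Delta_0\gtrsim|k|^{3/2}$ when $kk'<0$. By Lemma 2.4(1) the other terms are $\lesssim_*1+A(f)$, and $A(f)^4\lesssim Y_0$ by (3.1). Also $\sup Y_0\lesssim\mathbf Y_0$.

Differentiating the normalization of $s$ gives $\int\chi_2(W\cos\theta-V\sin\theta)=0$, where $\int\chi_2\cos\theta\ge\frac12$. Hence $|\widetilde W(0)|\lesssim_*1+\|w\|_{1/2,0}$. ∎

## 4 Energy estimates

Let $p=(p^+,p^-)$ be a pair of real even symbols of order $2\sigma$. The estimates below are linear in finitely many seminorms of $p$. Put
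$$\mathbf E_\sigma=C_*(1+\mathbf Y_0^{1/2})(1+\|w\|_\sigma^2)+\mathbf S_\sigma^{1/2}\big(\mathbf R_\sigma+\mathbf R_0\|w\|_\sigma\big).$$

**Lemma 4.1.** *There are a density $\rho=\rho^{(2)}+\rho^{(3)}+\rho^*$ and a flux $j=j^{(2)}+j^{(3)}$, linear in $p$, such that $\rho^{(2)}=\sum_\pm w^\pm p^\pm(D)w^\pm$ and*
$$\partial_t\tilde\rho+\partial_s(\tilde j-\widetilde W\tilde\rho)=\mathfrak e,\qquad\|\mathfrak e\|_{L^1}\lesssim\mathbf Y_\sigma+\mathbf E_\sigma .$$
*Here $j^{(2)}$ is the flux of $\rho^{(2)}$ under the linear flow. The terms $\rho^{(3)}=O(N_1^{2\sigma-1})$ and $j^{(3)}=O(N_1^{2\sigma+1/2})$ are cubic. The term $\rho^*=O_*(N_1^{2\sigma-3/2})$ is quadratic and involves only frequencies above a constant $K_*$, which can be taken as large as we wish. In particular $|\tilde\rho(s)|\lesssim\|w\|^2_{\sigma,s}$.*

*Proof.* Only $|\bar\xi|\le3$ matters. Up to a derivative that we may ignore by symmetry of the definition, we take $\rho^{(2)}$ with its symmetrized symbol $\frac12(p^\pm(\xi_1)+p^\pm(\xi_2))$. Then $j^{(2)}$ has this symbol multiplied by $\pm(\omega(\xi_1)+\omega(\xi_2))/\bar\xi$.

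*Step 1: the cubic correction.* Symmetrize the cubic term that $\mathcal N_2$ produces in $\partial_t\rho^{(2)}$. By a smooth partition of unity and relabelling, we may assume that its symbol $c$ is supported where $N=\langle\xi_1\rangle\le2\min\{\langle\xi_2\rangle,\langle\xi_3\rangle\}$. Let $c^\flat(\xi_1,\xi_2)$ be its value at $\bar\xi=0$. By Lemma 2.4(3), $c-c^\flat=\bar\xi\,O(N_1^{2\sigma+1/2})$, and we put this in the flux.

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the signs of the three components, and let $\Theta=\sum\epsilon_l\omega(\xi_l)$ at $\bar\xi=0$. For large $\xi$ and $0\le\eta\le\xi$,
$$\omega(\xi+\eta)-\omega(\xi)-\omega(\eta)\gtrsim\xi^{3/2}\eta .$$
Therefore, when $N_1$ is large, there are two cases.

- If $\epsilon_2\ne\epsilon_3$, then $|\Theta|\gtrsim N_1^{5/2}$ and $c^\flat=O(N_1^{2\sigma+1}N^{1/2})$.
- If $\epsilon_2=\epsilon_3$, then $|\Theta|\gtrsim N_1^{3/2}|\xi_1|$ and $c^\flat=O(N_1^{2\sigma}N^{3/2})$. Indeed, by Lemma 2.4(3), the first-order terms combine into a multiple of $\xi_2p(\xi_3)+\xi_3p(\xi_2)$.

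Let $\rho^{(3)}$ have symbol $b(\xi_1,\xi_2)=c^\flat/i\Theta$, cut off smoothly where $N_1$ is bounded and where $\epsilon_2=\epsilon_3$, $|\xi_1|\le1$. Then
$$|\partial_1^l\partial_2^{l'}b|\lesssim\langle\xi_1\rangle^{-l}\langle\xi_2\rangle^{2\sigma-1-l'}.$$
The linear flow acting on $\rho^{(3)}$ cancels $c^\flat$, up to another flux $O(N_1^{2\sigma+1/2})$ and the part that was cut off. The latter is $O(N_1^{2\sigma})$ with $N_3$ bounded, so it contributes $\lesssim\|w\|_\sigma^2$.

*Step 2: the far field.* By Lemma 2.4(4), $\mathcal N_1^*$ contributes, modulo terms $O_*(N_1^{2\sigma})$,
$$\sum_{l=1,2}c_l\,w^+q_l(D)w^-,$$
with $q_l$ of order $2\sigma+1$. Put $\rho^*=\sum c_l\,w^+b_l(D)w^-$, where $b_l=-q_l/2i\omega$ is cut off to $|\xi|\ge K_*$. The linear flow acting on $\rho^*$ cancels this contribution modulo $O_*(N_1^{2\sigma})$.

By Lemma 2.3, the terms containing $D_tc_l$ are $\lesssim_*(1+\|w\|^2_{1/2,s})\|w\|^2_{\sigma-3/4,s}$. This is at most $Y_\sigma+C_*\|w\|^2_{\sigma,s}$, because
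$$|k||k'|^{2\sigma-3/2}\lesssim|k|^{-1/2}\Delta_\sigma+|k'|^{2\sigma}.$$

*Step 3: transport.* Regard a density as an expression in $(\kappa,U)$, with symbol $q$. Insert $(W\kappa)_s$ or $(WU)_s$ in each argument and subtract $\partial_s(\widetilde W\rho)$. The result is multilinear in $W_s$, whose frequency we call $\xi_0$, and in $(\kappa,U)$. Its symbol is
$$\sum_l\frac{(\xi_lq)(\xi+\xi_0e_l)-(\xi_lq)(\xi)}{\xi_0}-q(\xi)+\Big(\xi_0+\sum_{l\ge1}\xi_l\Big)\frac{1-\widehat\Phi(\xi_0)}{\xi_0}\,q(\xi).\tag{4.1}$$
Use the mean value theorem when $|\xi_0|\le\langle\xi_l\rangle/2$, and estimate the terms separately otherwise. Expressed on $w$, (4.1) is then $O(N_1^{2\sigma})$ for $\rho^{(2)}$. It is $O(N_1^{2\sigma}/\min\{\langle\xi_1\rangle,\langle\xi_2\rangle\})$ for $\rho^{(3)}$, and $O_*(K_*^{-3/2}N_1^{2\sigma})$ for $\rho^*$.

We now substitute $W_s=\kappa V$ and use Lemma 2.4(1). Replacing $\Phi*(\widetilde W\rho)$ by $\widetilde W\tilde\rho$ costs $\|\widetilde W_s\|_{L^\infty}\|w\|_\sigma^2$, which Lemma 3.3 controls.

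*Step 4: the other nonlinear terms.* By Lemma 2.4, inserting $\mathcal N_n$ ($n\ge3$) in $\rho^{(2)}$ or $\rho^{(3)}$ gives terms $O(M_l)$, where $l$ is the resulting degree. So do the terms of Step 3 without far coefficients. Inserting $\mathcal N_2$ in $\rho^{(3)}$, with output frequency $\xi'$, gives $O(L^{2\sigma-1}\langle\xi'\rangle^{3/2})$, where $L\gtrsim\langle\xi'\rangle$ is the largest frequency in $b$. This is $O(M_4)$.

The terms with far coefficients are of three kinds. Those of degree $2$ are $O_*(N_1^{2\sigma})$. Those obtained from $\rho^*$ with $\mathcal N_n$ ($n\ge3$), or with transport by $\kappa V_n$, are $K_*^{-3/2}O_*(M_l)$. All others are $O_*(M_l')$. For large $K_*$, Lemma 3.2 bounds all these terms, provided that the quartic terms without far coefficients are degenerate.

*Step 5: degeneracy.* Let all four frequencies be near $\pm K$, so that two are positive and two negative. Put $\delta=1+\sum||\xi_j|-K|$. The quartic terms come from (4.1) with $\kappa V_1$, from $\mathcal N_2$ inserted in $\rho^{(3)}$, and from
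$$\partial_s^2\operatorname{Re}\big(\mathcal K_2(U-iV_1)-i\mathcal K_1V_2\big),\qquad\partial_s\big(V_1V_2-\tfrac12\kappa^3\big)$$
inserted in $\rho^{(2)}$.

Some of them contain an inner quadratic expression $\kappa V_1$, $\mathcal N_2$ or $V_2$ applied to frequencies of opposite signs. Its output frequency is $O(\delta)$. By (3.2), Lemma 2.4(3) and (2.9) respectively, such a term is $O(K^{2\sigma-1/2}\delta)$.

In every other term, all derivatives of the symbol of positive order are $O(K^{2\sigma-1/2})$. For $\mathcal K_2$ this follows from $\int_0^1|\gamma^{(l)}(\eta+\lambda\xi)|d\lambda\lesssim\langle\eta\rangle^{-1}$, $l\ge1$. The remaining factors are classical symbols at frequencies comparable to $K$. The symbols are odd, by Lemma 2.4(5) and because $b$ is even. A symmetric odd symbol vanishes at $(K,K,-K,-K)$. Degeneracy follows.

*Step 6: the forcing.* The term $\mathfrak r$ contributes $\lesssim_*1+\|w\|_\sigma^2$. By Lemma 3.1, $\Lambda R$ contributes at $s$ at most a constant times
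$$\|w\|_{\sigma+3/4,s}\big(\|R\|_{\sigma-5/4,s}+\|R\|_{-5/4,s}\|w\|_{\sigma,s}\big).$$
The second term arises when $R$ carries the lowest frequency in $\rho^{(3)}$. The Cauchy–Schwarz inequality with weight $\varpi$ completes the proof. ∎

**Proposition 4.2.** *The function $G=1+\mathbf Y_0+\mathbf S_0$ is integrable on $[0,t^*)$. For each $\sigma\ge0$, if $\varepsilon$ is small enough, there is $F_\sigma\approx\|w\|_\sigma^2$ such that, for some $c>0$,*
$$F_\sigma'+c\,\mathbf S_\sigma\le C_*G\,(1+F_\sigma)+C\,\mathbf R_\sigma^2 .\tag{4.2}$$

*Proof.* We combine three functionals. The first is $E=\int\tilde\rho\,ds$ with $p^\pm=\langle\xi\rangle^{2\sigma}$. It satisfies $E\approx\|w\|_\sigma^2$ and $E'\lesssim\mathbf Y_\sigma+\mathbf E_\sigma$.

The second is $J=\int\vartheta_1\tilde\rho\,ds$, where $\vartheta_1$ is a primitive of $\varpi$ and $p^\pm=\pm\langle\xi\rangle^{2\sigma}$. The principal symbol of $j^{(2)}$ is $\frac52|\xi|^{2\sigma+3/2}$ on both components, and $|\tilde j^{(3)}|\lesssim\varepsilon\|w\|^2_{\sigma+3/4,s}$. Since $|s|\varpi$ is bounded, Lemma 3.3 gives
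$$J'\ge c\,\mathbf S_\sigma-C(\mathbf Y_\sigma+\mathbf E_\sigma)-C_*\mathbf S_0^{1/2}\|w\|_\sigma^2 .$$

For the third, let $B(k,k')=(k-k')(k^2+k'^2)^{\sigma-1/2}$. Since $\rho$ is linear in $p$, we can apply $p\mapsto\tilde\rho(s)$ to $B$ in its first variable and $p\mapsto\tilde\rho(s')$ in its second. Call the result $(\tilde\rho\otimes\tilde\rho)[B]$. A cutoff in $|k'|/|k|$ splits $B$ into two symbols, of orders $(2\sigma,0)$ and $(0,2\sigma)$ in the separate variables. Our linear estimates apply to these successively. With $\vartheta_2$ a primitive of $\pi_0$, put
$$I=\iint\vartheta_2(s-s')\,(\tilde\rho\otimes\tilde\rho)[B]\,ds\,ds',\qquad|I|\lesssim\varepsilon^2\|w\|_\sigma^2 .$$
By Lemma 4.1,
$$I'=\iint\pi_0(s-s')\,(\tilde j\otimes\tilde\rho-\tilde\rho\otimes\tilde j)[B]\,ds\,ds'+O\big(\mathbf E_\sigma+\varepsilon^2\mathbf Y_\sigma+(\mathbf Y_0+\mathbf E_0)\|w\|_\sigma^2\big).$$
Here $\widetilde W$ enters only through $\pi_0(s-s')(\widetilde W(s)-\widetilde W(s'))$, which Lemma 3.3 bounds.

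In the main integral, the average against $\pi_0$ lets us evaluate a quadratic factor at the same point as the other factor. The terms containing $j^{(3)}$ or $\rho^{(3)}$ are then $O(\varepsilon\mathbf Y_\sigma)$ by Lemma 3.2(4). For those containing $\rho^*$, use
$$|k|^{2\sigma_1+3/2}|k'|^{2\sigma_2-3/2}\lesssim K_*^{-3/2}\Delta_\sigma+(|k|+|k'|)^{2\sigma}\qquad(|k'|\ge K_*).$$
For large $K_*$ they are at most $\varepsilon\mathbf Y_\sigma+C_*\|w\|_\sigma^2$.

There remains the term formed from $j^{(2)}$ and $\rho^{(2)}$. The group velocity is $\mathsf v=\pm\omega'(\xi)=\frac52k|k|^{1/2}+O(1)$. Since $\widehat\Phi=P*P$, this term equals
$$\iiiint\pi_0(s-s')\,B\cdot(\mathsf v-\mathsf v')\,|w_\xi(s)|^2|w_{\xi'}(s')|^2\,d\xi\,d\xi'\,ds\,ds',$$
up to the error made in freezing the symbol on unit intervals. By Lemma 3.1, applied in each pair of arguments, that error is bounded by the integral defining $\mathbf Y_\sigma$, with $\Delta_\sigma$ replaced by
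$$C(|k|+|k'|)^{2\sigma-1/2}|k-k'|+C(|k|+|k'|)^{2\sigma}.$$
On the other hand $B\cdot(\mathsf v-\mathsf v')\ge c\Delta_\sigma-C(|k|+|k'|)^{2\sigma}$. By Young's inequality, for small $\varepsilon$,
$$I'\ge c\,\mathbf Y_\sigma-C\mathbf E_\sigma-C(\mathbf Y_0+\mathbf E_0)\|w\|_\sigma^2 .$$

Put $F_\sigma=E-\lambda I-\lambda^{-1}J$. Choose $\lambda$ large and then $\varepsilon$ small. Then $F_\sigma\approx\|w\|_\sigma^2$ and
$$F_\sigma'+\mathbf Y_\sigma+c\,\mathbf S_\sigma\le C\mathbf E_\sigma+C(\mathbf Y_0+\mathbf E_0)\|w\|_\sigma^2+C_*\mathbf S_0^{1/2}\|w\|_\sigma^2 .$$
By Lemma 2.2 and (2.5), $\mathbf R_0\lesssim_*1+\mathbf S_0^{1/6}$. For $\sigma=0$ we therefore obtain $F_0'+\frac12\mathbf Y_0+\frac c2\mathbf S_0\le C_*$, so $G$ is integrable. For general $\sigma$, Young's inequality gives (4.2). ∎

## 5 Regularity

**Theorem 5.1.** *Let $g>0$ and $T\ge0$. Every state is the initial value of a unique smooth solution of (1.1), defined on a maximal interval $[0,t^*)$. If $t^*<\infty$, then either*
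$$\inf_{0\le t<t^*}d(t)=0,$$
*or $T=0$ and $\ell$ is unbounded on $[0,t^*)$.*

*Proof.* Local existence and uniqueness are proved in the Appendix. Suppose that $t^*<\infty$ and that neither alternative holds. Since $T\ell\le\mathcal L$, (2.1) holds. Fix an integer $m\ge4$, put $\sigma=m+\frac34$, and take $\varepsilon$ small enough for the exponents $0,\frac12,\frac54,\sigma$. By (2.5) and Young's inequality, a term $C_*\mathbf T_r^2$ on the right of (4.2), with exponent $r$, can always be absorbed.

*Step 1: the vorticity stays in a bounded set.* By Lemma 2.2 and (4.2), $\|w\|_{1/2}$ is bounded and
$$\mathfrak u:=1+\mathbf S_{1/2}^{1/2}\in L^2(0,t^*).$$
We have $\|w\|_{5/4,s}\lesssim\langle s\rangle^{5/8}\mathfrak u$, and $v$ is bounded. Sobolev embedding and Lemma 2.1 give
$$|u|+|\mathbf z''|\lesssim_*\langle x\rangle^{5/8}\mathfrak u .$$
The growth in $x$ is sublinear, so particles starting in a bounded set remain in one.

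Thus $\zeta$ is supported in a fixed bounded set. Away from this set $\tau$ and $R$ decay exponentially. In the rest of the proof, norms of $u$, $\mathbf u$ and $\mathbf z$ are taken on a fixed bounded neighbourhood of it. Put
$$\mathcal M=e+F_\sigma+\|\zeta\|^2_{H^m(\Omega)},\qquad L=\log\mathcal M .$$

*Step 2: the critical exponent.* Let $q$ have bounded support in $\Sigma$. The part of $\mathcal Bq$ at dyadic frequency $K$ has $L^2$ norm
$$\lesssim\int Ke^{-K|\beta|/2}\|q_K(\cdot,\beta)\|_{L^2}d\beta\lesssim_*\min\{\|q\|_{L^\infty},\,K^{-1/2}\|q\|_{H^1}\},$$
where $q_K$ is the corresponding part of $q$ (for the lowest frequencies, the integral over $\beta$ is simply bounded). Summing squares over $K$ gives $\|\mathcal B(\zeta\mathbf u)\|_0\lesssim_*\mathfrak uL^{1/2}$. In the same way $\|\tau\|_1\lesssim_*L^{1/2}$. As $\tau$ is bounded, (2.6) and the product rule in $H^1$ give
$$\mathbf R_{5/4}\lesssim_*\mathfrak uL^{1/2}+\mathbf T_{5/4}.$$
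By (4.2) and Gronwall's lemma,
$$\int_0^t\mathbf S_{5/4}\lesssim_*1+\int_0^t\mathfrak u^2L .\tag{5.1}$$

The quantity $\mathbf S_{5/4}^{1/2}$ controls $U$ locally in $H^{3/2}$. It therefore controls $Us_\alpha$ in the same space, since $\|\kappa\|_{1/2}$ is bounded. By the Brezis–Wainger inequality [BW], the potential part of $\mathbf u$ has gradient $\lesssim_*(1+\mathbf S_{5/4}^{1/2})L^{1/2}$. The other part is the rotated gradient of $\Psi\circ\mathbf z$, whose Laplacian $-\zeta|\mathbf z'|^2$ is bounded. Its gradient is $\lesssim_*L$, by the usual logarithmic estimate [BKM]. Returning to $\Omega$,
$$\|\nabla u\|_{L^\infty}\lesssim_*L+\mathbf S_{5/4}+\mathfrak u^2 .\tag{5.2}$$

*Step 3: high derivatives.* We use Moser's product estimate, and the bound
$$\|q\circ\mathbf z\|_{H^r}\lesssim_*\|q\|_{H^r}+\|q\|_{L^\infty}\|\mathbf z'\|_{H^r}$$
for bi-Lipschitz changes of variable. By Lemma 2.1, the $H^{m+1}$ norm of $\mathbf z'$ is $\lesssim_*\mathcal M^{1/2}$. Hence so are the norms of $\zeta\circ\mathbf z$ in $H^m$, of $\Psi\circ\mathbf z$ in $H^{m+2}$ and of $\tau$ in $H^{m+1/2}$.

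The functions $\zeta$ and $\tau$ are bounded. The functions $U$, $V$, $\mathbf u$ and a primitive of $R$ are locally bounded by $C_*\mathfrak u$. Since $\mathcal B$ maps $H^m(\Sigma)$ to $H^{m-1/2}$ and $\sigma+\frac14=m+1$, we obtain from (2.6)
$$\|u\|_{H^{m+1}}+\mathbf R_\sigma\lesssim_*\mathfrak u\,\mathcal M^{1/2}+\mathbf T_\sigma .\tag{5.3}$$
Differentiating the vorticity equation and using the Gagliardo–Nirenberg inequality on the uniformly Lipschitz domain $\Omega$,
$$\frac d{dt}\|\zeta\|^2_{H^m}\lesssim_*\big(\|\nabla u\|_{L^\infty}\|\zeta\|_{H^m}+\|\zeta\|_{L^\infty}\|u\|_{H^{m+1}}\big)\|\zeta\|_{H^m}.$$
Add this to (4.2), use (5.2) and (5.3), and absorb $\mathbf T_\sigma^2$. The result is
$$L'\lesssim_*G+\mathfrak u^2L+\mathbf S_{5/4}.$$
With (5.1) this gives $L(t)\lesssim_*1+\int_0^t\mathfrak u^2L$. As $\mathfrak u^2$ is integrable, $L$ is bounded.

Since $m$ is arbitrary, all Sobolev norms of $\kappa,U,\zeta$ are bounded on $[0,t^*)$. So are those of $y$ and $\theta$, because $y_t=W\sin\theta+V\cos\theta$ and $\theta_t=V_s+W\kappa$. Time derivatives are bounded by the equations. The solution therefore converges to a state at $t^*$ and can be continued, which is a contradiction. ∎

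**Theorem 5.2.** *The solution is global if $T>0$ and (1.2) holds. For any $T\ge0$ it is also global if initially $|\theta|\le\pi/4$ and $\mathcal L$ is below a constant depending only on $g$ and $Q$. In the latter case it remains the graph of a function $\eta$ with $\|\eta\|_2\le C(g)\mathcal L^{1/2}$.*

*Proof.* Assume (1.2). By (2.2) with $T'=T$, and the concavity of its integrand, $\max|y|$ stays below a constant less than $Q$.

Next, $\mathcal L\ge2\sqrt T\int|\kappa||\sin(\theta/2)|ds$, and $\theta$ vanishes at both ends. If the range of $\theta$ contains an interval $[-\theta_-,\theta_+]$ of length at most $\pi$, with $\theta_\pm\ge0$, it follows that
$$\mathcal L\ge8\sqrt T\Big(2-\cos\frac{\theta_+}2-\cos\frac{\theta_-}2\Big)\ge16\sqrt T\Big(1-\cos\frac{\theta_++\theta_-}4\Big).$$
So the range of $\theta$ has length at most $\pi-2\delta$ for some fixed $\delta>0$. Then $|z(s)-z(s')|\ge|s-s'|\sin\delta$, and Theorem 5.1 applies.

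In the second case, as long as $|\theta|\le\pi/3$ we have $\int y^2ds\le4\mathcal L/g$ and $\int y_{ss}^2ds\le2\mathcal L$. Hence $y$, $y_s=\sin\theta$ and $\ell$ are small. By continuity this persists. ∎

**Remarks.** 1. The threshold (1.2) involves the vorticity only through the kinetic energy.

2. The first number in (1.2) is twice the surface energy needed to form a vertical tangent. When $g$ is small and $Q$ is large, (1.2) admits overhanging profiles.

## 6 On stability

Let $T=0$ and $Q=1$. For a graph $y=\eta(x)$, let $\phi$ be the trace of $\varphi$. We measure $(\eta,\phi)$ in the norm $\|\eta\|_2+\|\phi_x\|_{-1/2}$. Write
$$\mathcal E(\eta,\phi)=\mathcal L-\tfrac12\|v\|_{L^2}^2,\qquad\mathcal I(\eta,\phi)=-\int\eta\,\phi_x\,dx .$$

Groves, Hewer and Wahlén [GHW] proved the following, stated here after a change in the unit of time. There is a ball about the origin of $H^2$ such that, for $g$ and then $\mu>0$ sufficiently small:

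- the set $D_\mu$ of minimizers of $\mathcal E$, subject to $\mathcal I=2\mu$ and to $\eta$ lying in the ball, is non-empty;
- the minimum is $O(\mu)$;
- every minimizing sequence has a subsequence that converges, after translations, to a point of $D_\mu$.

The elements of $D_\mu$ are solitary waves. Their stability is deduced in [GHW] for irrotational solutions, over the time for which these exist.

**Theorem 6.1.** *Let $g$ and $\mu$ be as above, with $\mu$ small. For every $\epsilon>0$ there is $\delta>0$ with the following property. If a state is a graph and*
$$\operatorname{dist}\big((\eta,\phi),D_\mu\big)+\|v\|_{L^2}+\|\zeta\|_{L^1}<\delta,$$
*then the solution is smooth for all $t\ge0$, remains a graph, and satisfies*
$$\operatorname{dist}\big((\eta(t),\phi(t)),D_\mu\big)+\|v(t)\|_{L^2}<\epsilon .$$

*Proof.* For small $\mu$ and $\delta$, Theorem 5.2 shows that the solution is global and that $\eta$ stays in the ball.

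The impulse $\int y(U+\tau)ds+\int_\Omega y\zeta$ is conserved. Indeed, by (2.3) the derivative of its first term is
$$\int\Big[(U+\tau)V\cos\theta+\tfrac12\big((U+\tau)^2-V^2\big)\sin\theta\Big]ds .$$
That of the second is $\int_\Omega\zeta u_2$, which is the opposite quantity by Green's formula. The impulse equals $-\mathcal I+\int_\Omega(y-y^\natural)\zeta$, and $\|\zeta\|_{L^1}$ is conserved. Hence $\mathcal I(t)=2\mu+o(1)$ as $\delta\to0$, uniformly in $t$. Also
$$\mathcal E(t)+\tfrac12\|v(t)\|_{L^2}^2=\min\mathcal E+o(1).$$

Take any sequence $\delta_n\to0$, with corresponding solutions and times $t_n$. After $\phi(t_n)$ is multiplied by factors tending to $1$, we have a minimizing sequence. Its distance to $D_\mu$ tends to zero, and $\|v(t_n)\|_{L^2}\to0$. ∎

## 7 Appendix: local existence and uniqueness

### Existence

Rescale so that the initial state satisfies (2.4) with a margin. Take as unknowns the curve, $U$, and the vorticity pulled back to $\Sigma$, with the normalization $W(0)=0$. The vorticity equation becomes
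$$\zeta_t+\mathbf b\cdot\nabla\zeta=0,\qquad\mathbf b=(u\circ\mathbf z-\mathbf z_t)/\mathbf z' .$$
Here $\mathbf z_t/\mathbf z'$ is the holomorphic function that is real on the bottom, has imaginary part $V\alpha_s$ on the top, and has zero real part at the origin. So $\mathbf b$ is determined by the state and is tangent to $\partial\Sigma$.

For $0<\nu\le1$, let the curve move with normal velocity $V+\nu\kappa$, and add $\nu U_{ss}$ to the equation for $U$. Keep the formulae (2.6), (2.7) and the definition of $\mathbf b$.

Consider a set of states on which (2.1) and (2.4) hold, the support of $\zeta$ is bounded, and $\|w\|_{19/4}+\|\zeta\|_{H^4}$ is bounded. Let $\sigma=m+\frac34$, $m\ge4$. By (2.8) with a larger exponent, and the estimates leading to (5.3),
$$\|V-\mathcal TU\|_{\sigma+1}+\|R\|_{\sigma-3/2}+\|\mathbf b\|_{H^m_{\rm loc}}\lesssim_*1+\|w\|_\sigma+\|\zeta\|_{H^m}.\tag{7.1}$$
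The regularized problem is thus a parabolic system for $(\theta,U)$, with constant-coefficient principal part and a nonlinearity that loses one derivative. It is coupled to a transport equation that loses none.

To solve it, evaluate the three quantities in (7.1) at time $\max\{t-\delta,0\}$. On each interval of length $\delta$ we then have a semilinear parabolic system and a linear transport equation. Duhamel's formula and (7.1) bound all Sobolev norms on a time interval independent of $\delta$. The curve moves by $z_t=(W+i(V+\nu\kappa))e^{i\theta}$, so it stays admissible for a short time. The boundary value problems defining $V,R,\mathbf b$ are uniquely solvable, so these quantities pass to locally smooth limits. Letting $\delta\to0$ gives a solution, which continues while the state remains in a set as above.

On such a set, $G$ is bounded and the proof of (4.2) applies to the regularized problem, with three changes.

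- The term $\nu w_{ss}$ contributes $-2\nu\|w_s\|_\sigma^2$ through $\rho^{(2)}$ in $E$. Through the corrections and through $\lambda I$ and $\lambda^{-1}J$, it contributes only a small multiple of $\nu\|w\|^2_{\sigma+1}$.
- The extra term $\nu\kappa^2$ in $W_s$ contributes $\lesssim_*\|w\|_\sigma^2$, by (4.1).
- The extra terms in $D_t\mathfrak h_0$ are bounded.

With (5.3) and the transport estimate, $\mathcal M'\lesssim_*\mathcal M$ uniformly in $\nu$. The case $m=4$ gives a time of existence independent of $\nu$. Each larger $m$, after a further rescaling, gives a uniform bound on that same interval.

Let $\nu\to0$. In the limit $\zeta$ is transported by $u$, so $u_t+u\cdot\nabla u$ is a gradient, which defines $\mathrm{Pr}$. Reversing the proof of (2.6) shows that $\mathrm{Pr}-\Pi$ is constant along $\mathcal S$. We have a smooth solution of (1.1).

### Uniqueness

Take two smooth solutions with the same initial state. For a short time the second surface is a normal graph $\eta$ over the first. Extend the second stream function and pressure smoothly across their boundary. Let $u'$ and $q$ be the differences of the velocities and of the pressures on the first domain, and let $\mathrm D$ be the material derivative of the first flow. Taylor's formula gives
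$$\mathrm Du'+u'\cdot\nabla u+\nabla q=r_1,\qquad\operatorname{div}u'=0\qquad\text{in }\Omega,$$
$$\mathrm D\eta=u'\cdot n+c_1\eta+r_2,\qquad q=\eta_{ssss}+(c_2\eta_s)_s+c_3\eta+r_3\qquad\text{on }\mathcal S .$$
The coefficients are smooth and bounded, with $c_2=\frac52\kappa^2-T$. For a large constant $\lambda$, put
$$\mathcal D=\int_\Omega|u'|^2+\int\big(\eta_{ss}^2-c_2\eta_s^2+\lambda\eta^2\big)ds .$$
The remainders $r_l$ are bounded in $H^2$ by the square of a fixed Sobolev norm of $(u',\eta)$; for $q$, use its elliptic equation. All higher norms are bounded, so by interpolation the remainders are bounded by a constant times $\mathcal D^{1/2}$.

Multiplying the first equation by $u'$ and integrating by parts now gives $\mathcal D'\le C_*\mathcal D$. Hence $\mathcal D=0$ and the two solutions coincide. ∎
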